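\documentclass[a4paper,12pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem*{Problem}{Doubling Problem}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem*{CorollarySmall}{Corollary \ref{cor:small}}
\newtheorem*{TheoremGeom}{Theorem \ref{thm:geometric}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\calF}{\mathcal{F}}

\title{Finiteness Properties of Kac--Moody Groups over an\\ Arbitrary Finite Field: a Doubling Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Kac--Moody group over a finite field is of type $F_{2m+1}$ whenever its positive unipotent subgroup is of type $F_m$. Nothing is assumed about the diagram or the size of the field, and the number $2m+1$ cannot be improved. In particular, all $2$-spherical Kac--Moody groups over $\F_q$ with $q\ge 4$, and all simply laced ones over any finite field, are of type $F_3$.
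\end{abstract}

Let $A=(a_{st})_{s,t\in S}$ be a generalized Cartan matrix with Weyl group $W$, and let $G$ be the minimal split Kac--Moody group of type $A$ over the finite field $\F_q$, in the sense of \cite{Tit87}. Let $U_+$ be the subgroup generated by the positive root groups. The matrix is \emph{$n$-spherical} if any $n$ or fewer elements of $S$ generate a finite subgroup of $W$.

If $A$ is untwisted affine and $|S|=n+1$, then $U_+$ and $G$ are essentially Chevalley groups of rank $n$ over $\F_q[t]$ and $\F_q[t,t^{-1}]$. The first is of type $F_{n-1}$ by Bux, Gramlich and Witzel \cite{BGW09}. The second is of type $F_{2n-1}$ and not of type $F_{2n}$, as conjectured by Abramenko \cite[Conjecture~3]{Abr96} and proved by Witzel \cite{Wit10}. Both results hold for every $q$ and are now part of the Rank Theorem \cite{BKW13}. Their proofs depend on the buildings being Euclidean, which leaves the following question.

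\begin{Problem}
Let $A$ and $q$ be arbitrary. If $U_+$ is of type $F_m$, must $G$ be of type $F_{2m+1}$?
\end{Problem}

The known general implication is that $G$ is of type $F_m$, see \cite[\S I.6]{Abr96}. In low degree, Abramenko and M\"uhlherr \cite{AM97} showed that $U_+$ is finitely generated and $G$ is finitely presented if $A$ is $2$-spherical and $q\ge4$. In higher degree, Marchionna \cite{Mar26} recently extended the results of \cite{Abr96}. She shows that both $U_+$ and $G$ are of type $F_m$ if $A$ is $(m+1)$-spherical, its spherical subdiagrams are classical, and $q\ge 2^{2|S|-1}$. Bounds on $q$ enter because the relative links of a filtration have to be highly connected. Over small fields this can fail, and $U_+$ need not even be finitely generated in the $2$-spherical case \cite[\S I.6, Corollary~8]{Abr96}. We show that the answer to the problem is nevertheless always positive.

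\begin{MainTheorem}
Let $G$ be a Kac--Moody group of any type over any finite field. If $U_+$ is of type $F_m$, then $G$ is of type $F_{2m+1}$.
\end{MainTheorem}

The affine case shows that $2m+1$ is best possible for every $m$. Already $m=1$ and $m=2$ have unconditional consequences.

\begin{CorollarySmall}
If $a_{st}a_{ts}<\min\{q,4\}$ for all $s\ne t$, then $G$ is of type $F_3$. If in addition $|S|=3$ and $W$ is infinite, then $G$ is not of type $F_4$. If $A$ is $3$-spherical and $q\ge16$, then $G$ is of type $F_5$.
\end{CorollarySmall}

The first statement covers, for instance, $E_{10}(\F_2)$. By comparison, the results quoted above give $F_3$ in indefinite type only for $4$-spherical matrices and $q\ge 2^{2|S|-1}$.

The Main Theorem is a special case of a statement about twin buildings, which need not be Moufang.

\begin{TheoremGeom}
Let $G$ act on a locally finite twin building of finite rank, preserving types and transitively on pairs of opposite chambers. Let $B_+$ and $B_-$ be the stabilizers of two opposite chambers and assume that $B_+\cap B_-$ is finite. If $B_-$ is of type $F_a$ and $B_+$ is of type $F_b$, then $G$ is of type $F_{a+b+1}$.
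\end{TheoremGeom}

The method also shows that unitary forms of Kac--Moody groups inherit type $F_m$ from $U_+$ (Theorem~\ref{thm:flip}). In particular they are finitely generated in the $2$-spherical case, whatever the finite field. Their higher finiteness properties were studied over large fields in \cite{DGM09,KW13}.

Our height function is the metric codistance, introduced for Euclidean twin buildings in \cite{BGW09} and used on the product of the two halves in \cite{Wit10}. We define it on Davis realizations and do not analyze any links. The main new step is Proposition~\ref{prop:half}: a finiteness property of $B_-$, which is a global statement, forces small spheres to have small fillings that raise the height by at most a universal constant. Near a pair of points of large codistance, the codistance is almost a sum of two functions of one variable, so the local information from the two halves can be combined.

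The way we combine it is a metric version of the proof of Meinert's inequality for the $\Sigma$-invariants of a direct product, see \cite{Geh98,BG10}. Lowering a disc one simplex at a time is familiar from the work of Bieri and Renz \cite{BR88}. K\"ohl \cite{Koh26} uses it, together with a local approximation of the height, in his new proof of the Rank Theorem. He also proposes the height function that we use for unitary forms.

Section~\ref{sec:twin} contains the two estimates for the codistance that we need. Section~\ref{sec:descending} introduces the local filling condition and derives finiteness properties from it. The condition is verified for one half of the twin building in Section~\ref{sec:half} and for the product in Section~\ref{sec:product}. The theorems are deduced in Section~\ref{sec:proof}.

\section{Twin buildings}
\label{sec:twin}

Let $(\Delta_+,\Delta_-)$ be a twin building of type $(W,S)$ with Weyl distance $\delta$ and codistance $\delta^*$. We assume that $S$ and all panels are finite. We use the following facts from \cite[Section~5.8]{AB08}, where $c\in\Delta_+$, $e\in\Delta_-$ and $w=\delta^*(c,e)=\delta^*(e,c)^{-1}$.
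\begin{itemize}
\item[(T1)] If $c'$ is $s$-adjacent to $c$, then $\delta^*(c',e)\in\{w,sw\}$. If $e'$ is $s$-adjacent to $e$, then $\delta^*(c,e')\in\{w,ws\}$.
\item[(T2)] The chambers $c$ and $e$ lie in a twin apartment. This is a pair of apartments $\{c_u\}_{u\in W}\subseteq\Delta_+$ and $\{e_u\}_{u\in W}\subseteq\Delta_-$ with $\delta(c_u,c_v)=\delta(e_u,e_v)=\delta^*(c_u,e_v)=u^{-1}v$.
\end{itemize}

Let $K$ be the Davis chamber of $(W,S)$, and for $p\in K$ let $S(p)\subseteq S$ index the mirrors that contain $p$. The Davis realization $X_\pm$ of $\Delta_\pm$ consists of the classes $[c,p]$ with $c\in\Delta_\pm$ and $p\in K$, where $[c,p]=[c',p]$ if $\delta(c,c')\in\langle S(p)\rangle$. The same construction applied to $W$ gives the Davis complex $\Sigma$, on which $W$ acts properly by isometries.

All three spaces are locally finite piecewise Euclidean simplicial complexes with finitely many shapes. They are CAT(0), and the apartments of $X_\pm$ are isometrically embedded copies of $\Sigma$; see \cite{Dav98} or \cite[Chapter~12]{AB08}. Every geodesic segment is a finite concatenation of segments that each lie in a chamber \cite[Chapter~I.7]{BH99}. We write $d$ for all metrics, $B(x,L)$ for closed balls, and $D$ for the diameter of a chamber.

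\subsection*{The metric codistance}

Define $\mu\colon X_+\times X_-\to[0,\infty)$ by
\[
\mu\big([c,p],[e,p']\big)=d_\Sigma\big([1,p],[\delta^*(c,e),p']\big).
\]
This is well defined by (T1). Indeed, if $s\in S(p')$ then $[ws,p']=[w,p']$, and if $s\in S(p)$ then $s$ is an isometry of $\Sigma$ that fixes $[1,p]$ and takes $[w,p']$ to $[sw,p']$.

\begin{obs}
\label{obs:basic}
\begin{enumerate}
\item\label{item:chart} For chambers $c\subseteq X_+$ and $e\subseteq X_-$ there are isometric embeddings $\iota_+\colon c\to\Sigma$ and $\iota_-\colon e\to\Sigma$ such that $\mu(x,y)=d(\iota_+x,\iota_-y)$ on $c\times e$.
\item The function $\mu$ is $1$-Lipschitz in each variable.
\item\label{item:down} If $\mu(x,y)=h$, there is a geodesic $\gamma\colon[0,h]\to X_-$ with $\gamma(0)=y$ and $\mu(x,\gamma(\tau))=h-\tau$ for all $\tau$. The same holds with the variables interchanged.
\end{enumerate}
\end{obs}

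\begin{proof}
The first statement is the definition, and the second follows by subdividing geodesics. For the third, identify both halves of a twin apartment containing $x$ and $y$ with $\Sigma$. By (T2) this turns $\mu$ into $d_\Sigma$, and we take the geodesic from $y$ to $x$.
\end{proof}

The first estimate says that $\mu$ is nearly additive where it is large.

\begin{lem}
\label{lem:additive}
Let $h=\mu(x,y)>0$. For $x'\in B(x,\rho)$ and $y'\in B(y,\rho)$ we have
\[
\big|\mu(x',y')-\mu(x',y)-\mu(x,y')+h\big|\le 3\rho^2/h .
\]
\end{lem}

\begin{proof}
We first show that all $x,x'\in X_+$ and $y,y'\in X_-$ satisfy
\begin{equation}
\label{eq:quadrilateral}
\big|\mu(x,y)^2+\mu(x',y')^2-\mu(x',y)^2-\mu(x,y')^2\big|\le 2\,d(x,x')\,d(y,y').
\end{equation}
For the metric of a CAT(0) space in place of $\mu$, this is the quadrilateral inequality (see \cite{BN08}). It follows from the $4$-point condition \cite[II.1.11]{BH99} and the Cauchy--Schwarz inequality in the plane. By Observation~\ref{obs:basic}(\ref{item:chart}), inequality \eqref{eq:quadrilateral} therefore holds if $x,x'$ lie in one chamber and $y,y'$ lie in one chamber. In general, cut $[x,x']$ and $[y,y']$ into pieces that lie in chambers. The expression inside the absolute value and the right-hand side are both sums over all pairs of pieces, so \eqref{eq:quadrilateral} follows.

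Now write $\mu(x',y)=h+\alpha$, $\mu(x,y')=h+\beta$ and $\mu(x',y')=h+\eta$. Then $|\alpha|,|\beta|\le\rho$ and $|\eta|\le2\rho$. By \eqref{eq:quadrilateral},
\[
\big|2h(\eta-\alpha-\beta)+\eta^2-\alpha^2-\beta^2\big|\le2\rho^2 ,
\]
and hence $2h\,|\eta-\alpha-\beta|\le6\rho^2$.
\end{proof}

The second estimate lets us replace $y$ by a point of prescribed codistance from $x$. Up to an additive constant, the new function dominates the old one everywhere and almost agrees with it near $x$.

\begin{lem}
\label{lem:lowering}
Let $0<L<r\le h=\mu(x,y)$. There is a point $y_1\in X_-$ with $\mu(x,y_1)=r$ such that
\begin{align}
\mu(x',y)-h&\le\mu(x',y_1)-r &&\text{for all }x'\in X_+, \label{eq:global}\\
\mu(x',y_1)-r&\le\mu(x',y)-h+\frac{2L^2}{r-L} &&\text{for all }x'\in B(x,L). \label{eq:local}
\end{align}
\end{lem}

\begin{proof}
Take $\gamma$ as in Observation~\ref{obs:basic}(\ref{item:down}) and put $y_1=\gamma(h-r)$. Since $d(y,y_1)=h-r$, the Lipschitz property gives \eqref{eq:global}.

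Fix $\tau\in[0,h-r)$. Choose $\varepsilon>0$ and a chamber $e$ that contains $\gamma([\tau,\tau+\varepsilon])$. Every $z\in B(x,L)$ satisfies
\[
\mu(z,\gamma(\tau))\ge\ell, \qquad\text{where } \ell=h-\tau-L>0 .
\]
Choose a chamber $c$ containing $z$ and let $\iota_\pm$ be the embeddings for $c\times e$. Let $\vartheta(z)\in[0,\pi]$ be the Alexandrov angle in $\Sigma$ at $\iota_-\gamma(\tau)$ between $\iota_+z$ and $\iota_-\gamma(\tau+\varepsilon)$. By the first variation formula \cite[II.3.6]{BH99}, the right derivative of $\mu(z,\gamma(\cdot))$ at $\tau$ is $-\cos\vartheta(z)$. This shows that $\vartheta(z)$ does not depend on $c$, and that $\vartheta(x)=0$.

Let $z,z'\in B(x,L)$ lie in a common chamber. By the triangle inequality for angles, $|\vartheta(z)-\vartheta(z')|$ is at most the angle at $\iota_-\gamma(\tau)$ between $\iota_+z$ and $\iota_+z'$. This in turn is at most the Euclidean comparison angle $\omega$. Both sides adjacent to $\omega$ have length at least $\ell$, so $2\ell\sin(\omega/2)\le d(z,z')$. As $\omega\le\pi\sin(\omega/2)$, we get
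\[
|\vartheta(z)-\vartheta(z')|\le 2\,d(z,z')/\ell .
\]
For $x'\in B(x,L)$, summing along $[x,x']$ gives $\vartheta(x')\le2L/\ell$.

Hence the Lipschitz function $\tau\mapsto\mu(x',\gamma(\tau))+\tau$ has right derivative
\[
1-\cos\vartheta(x')\le\frac{2L^2}{(h-\tau-L)^2}.
\]
Integration over $[0,h-r]$ yields \eqref{eq:local}.
\end{proof}

\subsection*{The group action}

Until the end of Section~\ref{sec:product}, let $G$ be a group that acts on the twin building, preserving types and transitively on pairs of opposite chambers. Fix opposite chambers $c_+\in\Delta_+$ and $c_-\in\Delta_-$ with stabilizers $B_+$ and $B_-$, and assume that $B_+\cap B_-$ is finite. The function $\mu$ is $G$-invariant.

\begin{obs}
\label{obs:action}
The action of $G$ on $X_+\times X_-$ has finite stabilizers and is cocompact on each set $\{\mu\le t\}$. For $y\in c_-$, the action of $B_-$ on $X_+$ has finite stabilizers and is cocompact on each set $\{\mu(\cdot,y)\le t\}$.
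\end{obs}

\begin{proof}
The complex $X_+\times X_-$ is connected and locally finite, so all stabilizers are commensurable with $B_+\cap B_-$. Suppose that $c\times e$ meets $\{\mu\le t\}$. Since $W$ acts properly on $\Sigma$, the length of $\delta^*(c,e)$ is bounded in terms of $t$. By (T2), the chamber $c$ is then at bounded gallery distance from a chamber opposite $e$. Finally, $G$ is transitive on $\Delta_-$, and $B_-$ is transitive on the chambers opposite $c_-$.
\end{proof}

\section{Descending families of functions}
\label{sec:descending}

In this section $X$ is one of the CAT(0) complexes $X_+$, $X_-$ and $X_+\times X_-$. Let $\calF$ be a family of $2$-Lipschitz functions $X\to[0,\infty)$. For $m\ge0$ we call $\calF$ \emph{$m$-descending} if it satisfies the condition (D) below and the conditions $(\mathrm C_j)$ for $0\le j<m$.
\begin{itemize}
\item[(D)] For every $M$ there is an $R$ with the following property. If $f\in\calF$ and $f(x)\ge R$, then some $x'\in B(x,R)$ satisfies $f(x')\le f(x)-M$.
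\item[$(\mathrm C_j)$] There is a $\lambda\ge0$ such that for every $L$ there is an $R$ with the following property. If $f\in\calF$, $f(x)\ge R$ and $t\in\mathbb R$, then every map $\Sph^j\to B(x,L)\cap\{f\le t\}$ is null-homotopic in $B(x,R)\cap\{f\le t+\lambda\}$.
\end{itemize}
In both conditions $R$ may be enlarged. It is essential that the \emph{lag} $\lambda$ does not depend on $L$.

\begin{lem}
\label{lem:step}
Let $\calF$ be $m$-descending. There are constants $\kappa,t_0>0$ with the following property. For every $f\in\calF$ and every map $\varphi\colon Z\to X$ from a finite simplicial complex of dimension at most $m$, there is a map $\varphi'\colon Z\to X$ such that all $z\in Z$ satisfy
\[
d(\varphi(z),\varphi'(z))\le\kappa\qquad\text{and}\qquad f(\varphi'(z))\le\max\{f(\varphi(z))-1,\,t_0\}.
\]
\end{lem}

\begin{proof}
Let $\lambda$ be a lag for all $j<m$, and let $R_0$ be given by (D) for $M=m\lambda+2$. For $0\le j<m$ let $R_{j+1}\ge R_j+1$ be given by $(\mathrm C_j)$ for $L=R_j+1$. Put $\kappa=R_m+1$ and $t_0=3\kappa$.

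Subdivide $Z$ so that the image of each simplex has diameter at most $1/2$, and choose a point $x_\sigma\in\varphi(\sigma)$ for each simplex $\sigma$. We define $\varphi'$ over the skeleta so that $\varphi'(\sigma)\subseteq B(x_\sigma,R_{\dim\sigma})$. Call $\sigma$ \emph{high} if $f(x_\sigma)\ge R_{\dim\sigma}$.

A high vertex $v$ is sent to the point that (D) provides for $x_v$. Any other vertex $v$ is sent to $x_v$. Now let $\dim\sigma=j+1$. Then $\varphi'(\partial\sigma)\subseteq B(x_\sigma,R_j+1)$. If $\sigma$ is high, extend $\varphi'$ over $\sigma$ using $(\mathrm C_j)$, with $t$ the maximum of $f\circ\varphi'$ on $\partial\sigma$. Otherwise cone $\varphi'|_{\partial\sigma}$ to $x_\sigma$ along geodesics. This defines $\varphi'$, and the first inequality holds.

Let $z\in\sigma$. The function $f\circ\varphi$ varies by at most $1$ on $\sigma$. So if $f(\varphi(z))\ge\kappa$, then $\sigma$ and all its faces are high, and
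\[
f(\varphi'(z))\le f(\varphi(z))+1-M+m\lambda=f(\varphi(z))-1 .
\]
Otherwise $f(\varphi'(z))\le\kappa+2\kappa=t_0$.
\end{proof}

Applying the lemma $M$ times and joining consecutive maps by geodesic homotopies gives the following.

\begin{cor}
\label{cor:homotopy}
In the situation of Lemma~\ref{lem:step}, let $M$ be a positive integer. There is a homotopy $(\varphi_\tau)_{\tau\in[0,1]}$ with $\varphi_0=\varphi$ such that, pointwise on $Z$,
\[
d(\varphi_\tau,\varphi)\le M\kappa,\qquad f\circ\varphi_\tau\le\max\{f\circ\varphi,\,t_0\}+2\kappa,\qquad f\circ\varphi_1\le\max\{f\circ\varphi-M,\,t_0\}.
\]
\end{cor}

We use Brown's criterion in the following form, see \cite[Theorems~2.2 and~3.2]{Bro87} and \cite[Chapter~7]{Geo08}.

\begin{thm}[Brown]
\label{thm:brown}
Let $\Gamma$ act cellularly and with finite stabilizers on a contractible complex, which is the union of invariant cocompact subcomplexes $Y_1\subseteq Y_2\subseteq\cdots$. Then $\Gamma$ is of type $F_m$ if and only if for every $i$ there is an $i'\ge i$ such that every map $\Sph^j\to Y_i$ with $0\le j<m$ is null-homotopic in $Y_{i'}$.
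\end{thm}

The cells of $X$ have bounded diameter. So the sublevel sets of a Lipschitz function are cofinal with the subcomplexes they contain, and may be used in place of the $Y_i$.

\begin{prop}
\label{prop:criterion}
Let $\Gamma$ act on $X$ by cellular isometries with finite stabilizers. Let $f\colon X\to[0,\infty)$ be $2$-Lipschitz and $\Gamma$-invariant, with cocompact sublevel sets. If $\{f\}$ is $m$-descending, then $\Gamma$ is of type $F_m$.
\end{prop}

\begin{proof}
Let $j<m$. Extend a map $\Sph^j\to\{f\le t\}$ to a map of the $(j+1)$-disc to $X$, and apply Corollary~\ref{cor:homotopy} with $M$ large. At the end of the homotopy the disc lies in $\{f\le t_0\}$. During the homotopy its boundary stays in $\{f\le\max\{t,t_0\}+2\kappa\}$. So the sphere is null-homotopic in the latter set, and Theorem~\ref{thm:brown} applies.
\end{proof}

\section{One half of the twin building}
\label{sec:half}

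Consider the following families of $1$-Lipschitz functions on $X_+$ and $X_-$ respectively:
\[
\calF_+=\{\mu(\cdot,y)\mid y\in X_-\},\qquad \calF_-=\{\mu(x,\cdot)\mid x\in X_+\}.
\]
For these families Proposition~\ref{prop:criterion} has a converse.

\begin{prop}
\label{prop:half}
The group $B_-$ is of type $F_m$ if and only if $\calF_+$ is $m$-descending. The same holds for $B_+$ and $\calF_-$.
\end{prop}

Sufficiency follows from Observation~\ref{obs:action} and Proposition~\ref{prop:criterion}. In the other direction, Brown's criterion provides fillings, but it controls neither their lag nor their diameter. We first bound the lag.

\begin{lem}
\label{lem:lag}
Assume that $\calF_+$ is $j$-descending and that $B_-$ is of type $F_{j+1}$. There is a $\nu\ge0$ with the following property. If $f\in\calF_+$ and $Y\subseteq\{f\le t\}$ is a non-empty finite subcomplex of $X_+$, then the inclusion of the $j$-skeleton $Y^{(j)}$ is null-homotopic in $\{f\le t+\nu\}$.
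\end{lem}

\begin{proof}
Let $\kappa$ and $t_0$ be the constants of Lemma~\ref{lem:step}. Fix $y_0\in c_-$ and put $f_0=\mu(\cdot,y_0)$. By Theorem~\ref{thm:brown} there is a $t_1\ge0$ such that all spheres of dimension at most $j$ in $\{f_0\le t_0+D\}$ are null-homotopic in $\{f_0\le t_1\}$.

Let $f=\mu(\cdot,y)$. After translating by an element of $G$ we may assume $y\in c_-$, so that $|f-f_0|\le D$. Consider a map $\Sph^i\to\{f\le t'\}$ with $i\le j$. By Corollary~\ref{cor:homotopy} it is homotopic within $\{f\le t'+t_0+2\kappa\}$ to a map into $\{f\le t_0\}$. That map is null-homotopic in $\{f\le t_1+D\}$. So the original map is null-homotopic in $\{f\le t'+\nu_0\}$, where
\[
\nu_0=t_0+2\kappa+t_1+D
\]
depends neither on $f$ nor on $t'$.

Now extend the inclusion of $Y^{(j)}$ over the cone on $Y^{(j)}$, one dimension at a time, sending the cone point to a vertex of $Y$. Each of the $j+1$ steps raises $f$ by at most $\nu_0$. So $\nu=(j+1)\nu_0$ works.
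\end{proof}

To bound the diameter as well, we use Lemma~\ref{lem:lowering} to transport the filling problem to bounded codistance, where there are only finitely many such problems.

\begin{proof}[Proof of Proposition~\ref{prop:half}]
Let $B_-$ be of type $F_m$. Condition (D) holds by Observation~\ref{obs:basic}(\ref{item:down}). By induction we may assume that $\calF_+$ is $j$-descending for some $j<m$, and we have to prove $(\mathrm C_j)$. Let $\nu$ be as in Lemma~\ref{lem:lag}. We show that $\lambda=\nu+3D+1$ is a lag.

Let $L>0$ and put $r=L+2L^2$. Consider triples $(v,w,Y)$ where
\begin{itemize}
\item $v\in X_+$ and $w\in X_-$ are vertices with $\mu(v,w)\le r+2D$, and
\item $Y$ is a non-empty subcomplex of $X_+$ contained in $B(v,L+2D)$.
\end{itemize}
By Observation~\ref{obs:action} and local finiteness there are finitely many $G$-orbits of such triples. For one triple in each orbit, choose a null-homotopy of $Y^{(j)}$ in the set
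\begin{equation}
\label{eq:target}
\big\{\mu(\cdot,w)\le\max\nolimits_Y\mu(\cdot,w)+\nu\big\}.
\end{equation}
These finitely many null-homotopies have compact images. Hence there is an $R\ge r+3D$ such that, for every triple, $Y^{(j)}$ is null-homotopic in the intersection of \eqref{eq:target} with $B(v,R-D)$.

Now let $f=\mu(\cdot,y)$, let $h=f(x)\ge R$, and let $\varphi\colon\Sph^j\to B(x,L)\cap\{f\le t\}$ be a map. Take $y_1$ from Lemma~\ref{lem:lowering}, and choose vertices $v$ and $w$ within distance $D$ of $x$ and $y_1$ respectively. Let $Y$ be the smallest subcomplex that contains the image of $\varphi$. Then $(v,w,Y)$ is one of our triples.

By \eqref{eq:local} and the choice of $r$, we have $\mu(\cdot,y_1)\le t-h+r+1$ on the image of $\varphi$. Therefore
\[
\max\nolimits_Y\mu(\cdot,w)\le t-h+r+1+2D .
\]
Within $Y$, the map $\varphi$ is homotopic to a map into $Y^{(j)}$. So $\varphi$ has a null-homotopy that lies in $B(x,R)$ and in \eqref{eq:target}. On this null-homotopy, \eqref{eq:global} gives
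\[
f\le\mu(\cdot,y_1)+h-r\le\mu(\cdot,w)+D+h-r\le t+\lambda .
\]
This proves $(\mathrm C_j)$. The statement for $B_+$ is symmetric.
\end{proof}

\section{The product of the two halves}
\label{sec:product}

\begin{prop}
\label{prop:product}
If $\calF_+$ is $a$-descending and $\calF_-$ is $b$-descending, then the family $\{\mu\}$ on $X_+\times X_-$ is $(a+b+1)$-descending.
\end{prop}

\begin{proof}
Condition (D) holds by Observation~\ref{obs:basic}(\ref{item:down}). Let $j\le a+b$. Choose $\kappa$ and $t_0$ so that Lemma~\ref{lem:step} holds for both $\calF_+$ and $\calF_-$, and put $\kappa'=D+2\kappa$. We prove $(\mathrm C_j)$ with lag
\[
\lambda=2D+2\kappa'+2 .
\]
Given $L>0$, put $L_1=L+2D$ and choose an integer $M\ge2L_1+2L+\kappa'$. Put
\[
\rho=L_1+M\kappa\qquad\text{and}\qquad R=\max\{t_0+M+L_1,\ 3\rho^2,\ 2\rho\}.
\]

Let $h=\mu(x,y)\ge R$, and let $\varphi\colon\Sph^j\to B((x,y),L)\cap\{\mu\le t\}$ be a map. The existence of $\varphi$ implies $t\ge h-2L$. Define $f=\mu(\cdot,y)$, $g=\mu(x,\cdot)$ and
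\[
\Phi(x',y')=f(x')+g(y')-h .
\]
All maps below take values in $B(x,\rho)\times B(y,\rho)$, which is contained in $B((x,y),R)$. On this set Lemma~\ref{lem:additive} gives
\begin{equation}
\label{eq:close}
|\mu-\Phi|\le1 .
\end{equation}

\emph{A first filling.} By cellular approximation, $\varphi$ is homotopic to a map $\varphi'$ into the $j$-skeleton, through a homotopy that keeps each point in its closed carrier cell. This homotopy stays in $\{\mu\le t+2D\}$ and in the contractible set $B(x,L+D)\times B(y,L+D)$.

Let $Y_+$ and $Y_-$ be the smallest subcomplexes that contain these two balls. They are finite, and they lie in $B(x,L_1)$ and $B(y,L_1)$ respectively. The map $\varphi'$ extends to a map $\psi$ from the $(j+1)$-disc to the $(j+1)$-skeleton of $Y_+\times Y_-$. Since $j+1\le a+b+1$, the image of $\psi$ lies in
\begin{equation}
\label{eq:skeleton}
\big(Y_+^{(a)}\times Y_-\big)\cup\big(Y_+\times Y_-^{(b)}\big).
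\end{equation}

\emph{Deforming the factors.} Note that $f\ge t_0+M$ on $Y_+$. Apply Corollary~\ref{cor:homotopy} to $f$ and the inclusion of $Y_+^{(a)}$. Extend the resulting homotopy to a homotopy $H^+_\tau\colon Y_+\to X_+$ that starts at the inclusion, using for each remaining simplex $\sigma$ a retraction
\[
\sigma\times[0,1]\to(\sigma\times\{0\})\cup(\partial\sigma\times[0,1]).
\]
Then the track of each simplex $\sigma$ lies in the union of $\sigma$ and the track of $\sigma^{(a)}$. Consequently $H^+$ takes values in $B(x,\rho)$, and
\begin{align}
f(H^+_\tau(x'))&\le f(x')+\kappa' &&\text{for } x'\in Y_+ \text{ and } \tau\in[0,1], \label{eq:noloss}\\
f(H^+_1(x'))&\le f(x')-M &&\text{for } x'\in Y_+^{(a)}. \label{eq:gain}
\end{align}
In the same way we get a homotopy $H^-_\tau\colon Y_-\to B(y,\rho)$ that satisfies the corresponding inequalities for $g$ and $Y_-^{(b)}$. Put $H_\tau=H_\tau^+\times H_\tau^-$.

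\emph{The final filling.} By \eqref{eq:close} and \eqref{eq:noloss},
\[
\mu\circ H_\tau\circ\varphi'\le\Phi\circ\varphi'+2\kappa'+1\le t+2D+2\kappa'+2=t+\lambda .
\]
On $Y_+\times Y_-$ we have $\Phi\le h+2L_1$. At each point of \eqref{eq:skeleton}, inequality \eqref{eq:gain} applies in one coordinate and \eqref{eq:noloss} in the other. Hence
\[
\mu\circ H_1\circ\psi\le h+2L_1-M+\kappa'+1\le h-2L+1\le t+1 .
\]
So the homotopy from $\varphi$ to $\varphi'$, the homotopy $H_\tau\circ\varphi'$ and the disc $H_1\circ\psi$ together form a null-homotopy of $\varphi$ in $B((x,y),R)\cap\{\mu\le t+\lambda\}$.
\end{proof}

Lemma~\ref{lem:additive} also controls the restriction of $\mu$ to a diagonal. By a \emph{flip} we mean an involution $\theta$ of $\Delta_+\sqcup\Delta_-$ that interchanges the two halves and preserves $\delta$ and $\delta^*$. A flip induces an isometry $X_+\to X_-$. Since $\delta^*(c',\theta c)=\delta^*(c,\theta c')^{-1}$, we have $\mu(x,\theta x')=\mu(x',\theta x)$ for all $x,x'\in X_+$. The function
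\[
\mu_\theta(x)=\mu(x,\theta x)
\]
on $X_+$ is $2$-Lipschitz.

\begin{prop}
\label{prop:diagonal}
Let $\theta$ be a flip. If $\calF_+$ is $m$-descending, then so is $\{\mu_\theta\}$.
\end{prop}

\begin{proof}
For $x\in X_+$ put $h=\mu_\theta(x)$ and $f=\mu(\cdot,\theta x)\in\calF_+$, so that $f(x)=h$. If $h\ge3\rho^2>0$, then Lemma~\ref{lem:additive} and the symmetry above give
\[
|\mu_\theta-(2f-h)|\le1\qquad\text{on }B(x,\rho).
\]
Condition (D) for $\mu_\theta$ therefore follows from (D) for $\calF_+$.

Let $j<m$ and let $\lambda$ be a lag for $\calF_+$. Given $L>0$, let $\rho\ge L$ be the constant provided by $(\mathrm C_j)$ for $\calF_+$, and assume $h\ge\max\{\rho,3\rho^2\}$. A $j$-sphere in $B(x,L)\cap\{\mu_\theta\le t\}$ lies in $\{2f\le t+h+1\}$. So it is null-homotopic in $B(x,\rho)\cap\{2f\le t+h+1+2\lambda\}$. On this set $\mu_\theta\le t+2\lambda+2$, so $2\lambda+2$ is a lag for $\mu_\theta$.
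\end{proof}

\section{Proof of the Main Theorem}
\label{sec:proof}

\begin{thm}
\label{thm:geometric}
Let $G$ act on a locally finite twin building of finite rank, preserving types and transitively on pairs of opposite chambers. Let $B_+$ and $B_-$ be the stabilizers of two opposite chambers and assume that $B_+\cap B_-$ is finite. If $B_-$ is of type $F_a$ and $B_+$ is of type $F_b$, then $G$ is of type $F_{a+b+1}$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:half}, the family $\calF_+$ is $a$-descending and $\calF_-$ is $b$-descending. By Proposition~\ref{prop:product}, the family $\{\mu\}$ is $(a+b+1)$-descending. Observation~\ref{obs:action} shows that Proposition~\ref{prop:criterion} applies to the action of $G$ on $X_+\times X_-$.
\end{proof}

\begin{thm}
\label{thm:flip}
Let $G$ act as in Theorem~\ref{thm:geometric}. Let $\theta$ denote both a flip and an involutory automorphism of $G$, and assume that $\theta(gc)=\theta(g)\theta(c)$ for all $g\in G$ and all chambers $c$. If $B_-$ is of type $F_m$, then so is the fixed group $G^\theta$.
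\end{thm}

\begin{proof}
The group $G^\theta$ acts on $X_+$ and preserves $\mu_\theta$. The stabilizer of a point $x$ fixes $(x,\theta x)$ and is therefore finite. By Propositions~\ref{prop:half} and~\ref{prop:diagonal}, the family $\{\mu_\theta\}$ is $m$-descending. By Proposition~\ref{prop:criterion}, it remains to show that $\{\mu_\theta\le t\}$ is cocompact.

As $c$ runs through the chambers that meet this set, the pairs $(c,\theta c)$ lie in finitely many $G$-orbits by Observation~\ref{obs:action}. Fix one such pair $(c_0,\theta c_0)$, and let $T$ be its finite stabilizer in $G$. Suppose that $(c,\theta c)=g(c_0,\theta c_0)$. Applying $\theta$ shows that also $(c,\theta c)=\theta(g)(c_0,\theta c_0)$, so $g^{-1}\theta(g)\in T$. If $c'$ and $g'$ give the same element of $T$, then $g'g^{-1}$ lies in $G^\theta$ and takes $c$ to $c'$. So each $G$-orbit accounts for at most $|T|$ orbits of $G^\theta$.
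\end{proof}

\begin{proof}[Proof of the Main Theorem]
A Kac--Moody group $G$ over $\F_q$ acts on a twin building whose panels have $q+1$ chambers. The action preserves types and is transitive on pairs of opposite chambers. The group $B_+\cap B_-$ is the standard torus, which is finite, and $U_+$ has finite index in $B_+$. For these facts see \cite{Tit87} and \cite[Chapter~8]{AB08}. The Chevalley involution takes $B_+$ to $B_-$, so both are of type $F_m$. Now apply Theorem~\ref{thm:geometric} with $a=b=m$.
\end{proof}

For the applications we need three known results. In the first two, $G$ is the Kac--Moody group of type $A$ over $\F_q$.
\begin{itemize}
\item[(a)] If $A$ is $2$-spherical and no residue of rank two is of type $B_2(2)$, $G_2(2)$ or $G_2(3)$, then $U_+$ is finitely generated \cite{AM97}; see also \cite[Theorem~1.5]{MR95}. The hypothesis says precisely that $a_{st}a_{ts}<\min\{q,4\}$ for $s\ne t$.
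\item[(b)] If $A$ is $3$-spherical and $q\ge16$, then $U_+$ is finitely presented \cite[Corollary~1.2]{DM07}.
\item[(c)] A group that acts on a contractible $n$-dimensional complex with finite stabilizers of unbounded order is not of type $FP_n$ \cite{Gan12}.
\end{itemize}

\begin{cor}
\label{cor:small}
If $a_{st}a_{ts}<\min\{q,4\}$ for all $s\ne t$, then $G$ is of type $F_3$. If in addition $|S|=3$ and $W$ is infinite, then $G$ is not of type $F_4$. If $A$ is $3$-spherical and $q\ge16$, then $G$ is of type $F_5$.
\end{cor}

\begin{proof}
The positive statements follow from (a), (b) and the Main Theorem. If $|S|=3$ and $W$ is infinite and $2$-spherical, then $X_+\times X_-$ has dimension $4$. The stabilizer of a pair of chambers of codistance $w$ contains a product of $l(w)$ root groups, of order $q^{l(w)}$, where $l(w)$ is the length of $w$. So (c) applies.
\end{proof}

The \emph{unitary form} of a Kac--Moody group over $\F_{q^2}$ is the fixed group of the composition of the Chevalley involution with the field involution.

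\begin{cor}
The unitary form of a Kac--Moody group over $\F_{q^2}$ is of type $F_m$ whenever $U_+$ is. It is finitely generated for every $q$ if $A$ is $2$-spherical, and finitely presented for $q\ge4$ if $A$ is $3$-spherical.
\end{cor}

\begin{proof}
The involution $\theta$ interchanges $B_+$ and $B_-$ and induces the identity on $W$. So $gB_\pm\mapsto\theta(g)B_\mp$ is a flip, and Theorem~\ref{thm:flip} applies. For the last two statements use (a) and (b) over the field $\F_{q^2}$.
\end{proof}

\section{Concluding remarks}

\begin{rem}
Theorem~\ref{thm:geometric} applies to every group with an RGD system of finite rank whose root groups and torus are finite \cite[Chapter~8]{AB08}. This includes the almost split Kac--Moody groups over finite fields.
\end{rem}

\begin{rem}
Write $\phi(\Gamma)$ for the supremum of all $m$ such that $\Gamma$ is of type $F_m$. The Main Theorem says that
\[
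\phi(G)\ge2\phi(U_+)+1 .
\]
Let $W$ be infinite and put $n=\dim\Sigma$. By (c), applied as in Corollary~\ref{cor:small}, we have $\phi(G)\le2n-1$. So equality holds whenever $U_+$ is of type $F_{n-1}$. We have not proved equality in general, nor have we determined $\phi(U_+)$ over small fields. Any lower bound for $\phi(U_+)$, however it is obtained, now gives the doubled bound for $G$ and the same bound for the unitary form.
\end{rem}

\end{document}
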